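\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cO}{\mathcal O}
\newcommand{\oE}{\overline E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
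\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\begin{document}

\title[Affine $G$-varieties with prescribed $U$-invariants]
{On normal affine $G$-varieties \\ with a prescribed algebra of $U$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group with a maximal unipotent subgroup~$U$. We classify all normal affine $G$-varieties $X$ with a prescribed quotient $Y=X/\!/U$, without any restriction on the complexity. In particular, we determine the closed points of Alexeev and Brion's moduli scheme $\mathrm M_Y$ for every normal~$Y$. As an application, we construct $G$-varieties from systems of $\mathbb P^1$-fibrations with arbitrary degenerate fibers.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $\Bbbk$ is algebraically closed of characteristic~$0$. We denote by $G$ a connected reductive group, by $B=TU$ a Borel subgroup with maximal torus $T$ and unipotent radical $U$, and by $\Lambda^+$ and $\Pi$ the corresponding sets of dominant weights and simple roots.

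Let $X$ be an irreducible affine $G$-variety. The algebra $\Bbbk[X]^U$ is finitely generated and graded by~$\Lambda^+$, and it is normal exactly when $X$ is~\cite{Po}. It determines $\Bbbk[X]$ as a $G$-module but not as an algebra. Conversely, let $Y=\Spec R$ be an affine $T$-variety with dominant weights. A \textit{$G$-structure} on $Y$ is an isomorphism class of $G$-algebras $A$ equipped with a graded isomorphism $A^U\simeq R$. When the weight spaces of $R$ have finite dimension, the $G$-structures are the closed points of the moduli scheme $\mathrm M_Y$ of Alexeev and Brion~\cite{AB}. Normal affine $T$-varieties are classified in~\cite{AH}, so the classification of normal affine $G$-varieties comes down to finding all $G$-structures on a normal~$Y$.

The answer is known when $Y$ is toric, that is, when $X$ is spherical. In this case $X$ is determined by $Y$ and its spherical roots~\cite{Lo}. The possible sets of spherical roots were found by Avdeev and Cupit-Foutou~\cite{ACF} and by Bravi and Van Steirteghem~\cite{BvS}, on the basis of the classification of spherical homogeneous spaces~\cite{Lu,BP,Cu}. In positive complexity, the Luna--Vust theory~\cite{LV,Tim} describes the normal varieties inside a given equivariant birational class, but it does not list the classes. Langlois~\cite{La} treated the varieties all of whose orbits are spherical. Knop~\cite{Kn} attached a root system to an arbitrary~$X$, which together with $Y$ no longer determines~$X$. We are not aware of a published description of the $G$-structures on a general normal~$Y$.

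In this paper, we obtain such a description. Let $\Lambda$ be the lattice generated by the weights of~$R$. A \textit{datum} for $Y$ consists of objects of two kinds.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For each $\sigma$ in an explicit finite set $\Sigma^b\subset\Lambda\setminus\Pi$, a rational function $t_\sigma$ on $Y$ of weight~$-\sigma$.
\item For each $\alpha$ in a subset $\Sigma^a\subset\Pi\cap\Lambda$, an \textit{$\alpha$-structure}. This is either a decomposition $\alpha^\vee=\varrho_1+\varrho_2$ together with a function of weight~$-\alpha$, as in the spherical case, or a realization of $R$ by binary forms on the fibers of a conic bundle (see Proposition~\ref{prop_types}).
\end{enumerate}
An $\alpha$-structure determines explicit valuations of $\Bbbk(Y)$, called $\alpha$-colors. A datum is \textit{admissible} if each of its members is regular at all $\alpha$-colors with $\alpha\in\Sigma^a$, and also along all $T$-stable prime divisors of $Y$ except those defined by simple coroots. Our main result (Theorem~\ref{thm_main}) is the following.

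\medskip
\textit{For every normal $Y$, the $G$-structures on $Y$ are in bijection with the admissible data for~$Y$.}
\medskip

The point of the theorem is that admissibility consists of inequalities only. The members of a datum must satisfy a system of nonlinear differential equations in order to define an action of the Lie algebra of~$G$, and these equations turn out to follow from regularity at the colors. For toric $Y$ the theorem becomes that of~\cite{ACF}. As an application in positive complexity, we show that $\mathbb P^1$-fibrations of a smooth Mori dream space come from a $G$-variety as soon as their intersection numbers form a Cartan matrix (see Theorem~\ref{thm_fibrations}).

To prove the theorem, we encode a $G$-structure by a solution of a Maurer--Cartan equation on $Y$ and solve this equation degree by degree. Most obstructions are regular sections of negative line bundles on rational curves, and so vanish. Kostant's theorem~\cite{Ko} confines the remaining ones to situations with a single root of~$\Sigma^a$, which are settled directly or by comparison with a spherical variety. The spherical classification is used only in the form of Theorem~\ref{thm_ACF}.

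The idea of treating existence as an obstruction problem for the horospherical degeneration is due to Cupit-Foutou~\cite{Cu}. Our $\alpha$-structures are versions of Zagier's canonical Rankin--Cohen algebras~\cite{Za}. The use of gauge transformations and of Kostant's theorem follows the patterns of~\cite{DS} and~\cite{CS}.

\subsection*{Organization of the paper}
Notation is fixed in \S\,\ref{sec_notation}. In \S\,\ref{sec_roots} we gather the facts we need on spherical roots and Lie algebra cohomology. The Maurer--Cartan equation is introduced in \S\,\ref{sec_MC}, and $\alpha$-structures are studied in~\S\,\ref{sec_alpha}. The classification is stated and proved in \S\,\ref{sec_main}. Applications are given in~\S\,\ref{sec_appl}.

\section{Notation and conventions}\label{sec_notation}

We fix a normal finitely generated domain $R=\bigoplus_{\lambda\in\Lambda^+}R_\lambda$ and put $Y=\Spec R$.

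$\Lambda$ is the lattice generated by the weights of~$R$;

$\Pi^p$ is the set of simple roots orthogonal to~$\Lambda$;

$P=LP_u\supset B$ is the parabolic subgroup attached to~$\Pi^p$, and $L'=(L,L)$;

$\fg=\fn\oplus\fl\oplus\fu$, where $\fl$ and $\fu$ are the Lie algebras of $L$ and $P_u$, and $\fn$ is opposite to~$\fu$;

$e_\delta\in\fg$ are root vectors with $[e_\delta,e_{-\delta}]=\delta^\vee$;

$E=\bigoplus_{\lambda\in\Lambda}E_\lambda$ is the localization of $R$ at all nonzero homogeneous elements;

$F=E_0$, so that $E\simeq F[\Lambda]$;

$\oE=\overline F[\Lambda_\QQ]$, where $\overline F$ is an algebraic closure of~$F$.

The ring $E$ is the fixed ring of the graded automorphisms of $\oE$ over~$E$, and derivations of $E$ extend uniquely to~$\oE$. We identify $\varrho\in\Hom(\Lambda,\Bbbk)$ with the \textit{Euler derivation} acting on $E_\lambda$ by the scalar~$\varrho(\lambda)$. The Euler derivation given by $\alpha^\vee$ is denoted by~$h_\alpha$.

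Elements of $\Pi\setminus\Pi^p$ are called \textit{nodes}. The nodes of $\gamma\in\QQ^+\Pi$ are those in~$\Supp\gamma$. An element of $\QQ\Pi\cap\Lambda_\QQ$ is determined by its coefficients at the nodes. Hence a positive combination of $k$ linearly independent elements of $\ZZ^+\Pi\cap\Lambda$ has at least $k$ nodes.

For a $G$-algebra $A$, the \textit{root monoid} $\Xi_A\subset\ZZ^+\Pi$ is generated by all $\lambda+\mu-\nu$ such that a product of simple submodules with highest weights $\lambda$ and $\mu$ contains one with highest weight~$\nu$.

By a \textit{valuation} we mean a nonzero, integer-valued, $T$-invariant divisorial valuation $v$ of~$\Bbbk(Y)$. It need not take the value~$1$. We extend it to $\oE$; all extensions are conjugate. We call $v$ \textit{central} if it is trivial on~$F$, and then regard it as a linear function on~$\Lambda$. We call $v$ \textit{special} if it is central and proportional to $\alpha^\vee$ for a node~$\alpha$.

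A \textit{chart} of $v$ is a finite graded extension $E'\subset\oE$ of $E$ with value group exactly~$\ZZ$. Charts exist, and by Abhyankar's lemma any two of them lie in a third. We write $\cO\subset E'$ for the subring where $v\ge0$, and $\varpi$ for a homogeneous element with $v(\varpi)=1$. Elements of $\cO$, and derivations or polyvectors of $E'$ preserving~$\cO$, are called \textit{regular} at~$v$. Enlarging the chart does not affect this notion. A homogeneous derivation $\eta$ is \textit{logarithmic} if $v(\eta y)\ge v(y)$ for all homogeneous~$y$. This property passes to algebraic extensions and implies regularity.

If $\eta$ is regular and $b=\eta\varpi/\varpi$, then expansion in Puiseux series in $\varpi$ shows that either $\eta$ is logarithmic or
\begin{equation}\label{eqn_leading}
v(b)=-1\quad\text{and}\quad v\bigl(\eta y/y-v(y)b\bigr)>-1\ \text{ for all homogeneous } y\in\oE\setminus\{0\}.
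\end{equation}

\begin{lemma}\label{lem_Euler}
Let $I\subset\Hom(\Lambda,\Bbbk)$ be a subspace and let $s\in E'_{-\gamma}\otimes I$ be a regular derivation. If $s\notin\cO\otimes I$, then $v$ is central, $v\in I$, and $v(\gamma)=1$.
\end{lemma}

\begin{proof}
If $v$ is not central, the weights of homogeneous units of $\cO$ span~$\Lambda_\QQ$, and applying $s$ to these units gives $s\in\cO\otimes I$. So $v$ is central and $v(\gamma)\ge1$. Then $s$ kills all homogeneous units, hence is a multiple of the Euler derivation~$v$. Regularity of $s(\varpi)$ gives $v(\gamma)=1$.
\end{proof}

\section{Generalities on spherical roots and cohomology}\label{sec_roots}

\subsection{The set $\Sigma^b$}

Let $\Sigma^b$ be the set of all $\sigma\in\Lambda$ that appear in Table~\ref{table}, have the nodes indicated there, and satisfy the following conditions. If $\sigma=2\alpha_1$, then $\alpha_1^\vee$ is even on~$\Lambda$. If $\sigma=\beta+\beta'$ is of type $\mathsf A_1\times\mathsf A_1$, then $\beta^\vee=\beta'^\vee$ on~$\Lambda$. Simple roots are numbered as in Bourbaki. A node $\beta$ of $\sigma$ is called \textit{positive} if $\langle\beta^\vee,\sigma\rangle>0$.

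\begin{table}[h]
\caption{The elements of $\Sigma^b$}\label{table}
\begin{tabular}{|c|c|c|c|}
\hline
Support & $\sigma$ & Positive nodes & Other node\\ \hline
$\mathsf A_1$ & $2\alpha_1$ & $\alpha_1$ & \\
$\mathsf B_r$, $r\ge2$ & $2\alpha_1+\ldots+2\alpha_r$ & $\alpha_1$ & \\
$\mathsf D_r$, $r\ge3$ & $2\alpha_1+\ldots+2\alpha_{r-2}+\alpha_{r-1}+\alpha_r$ & $\alpha_1$ & \\
$\mathsf B_3$ & $\alpha_1+2\alpha_2+3\alpha_3$ & $\alpha_3$ & \\
$\mathsf F_4$ & $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ & $\alpha_4$ & \\
$\mathsf G_2$ & $4\alpha_1+2\alpha_2$ & $\alpha_1$ & \\
$\mathsf C_r$, $r\ge3$ & $\alpha_1+2\alpha_2+\ldots+2\alpha_{r-1}+\alpha_r$ & $\alpha_2$ & $\alpha_1$ or none\\
$\mathsf B_r$, $r\ge2$ & $\alpha_1+\ldots+\alpha_r$ & $\alpha_1$ & $\alpha_r$\\
$\mathsf G_2$ & $\alpha_1+\alpha_2$ & $\alpha_2$ & $\alpha_1$\\
$\mathsf A_r$, $r\ge2$ & $\alpha_1+\ldots+\alpha_r$ & $\alpha_1,\alpha_r$ & \\
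$\mathsf A_1\times\mathsf A_1$ & $\beta+\beta'$ & $\beta,\beta'$ & \\ \hline
\end{tabular}
\end{table}

If $\sigma$ has one node, its coefficient there is at least~$2$. A non-positive node is a short root, and it is orthogonal to $\sigma$ except in type~$\mathsf G_2$.

In the notation of~\cite{ACF}, one has $\Sigma^b=\overline\Sigma(\Lambda\cap\Lambda^+)$. We shall use the following special cases of the results of that paper.

\begin{theorem}[\cite{ACF}]\label{thm_ACF}
\
\begin{enumerate}
\item Let $\Gamma=\Lambda\cap\Lambda^+$. The moduli scheme $\mathrm M_\Gamma$ of $G$-structures on $\Spec\Bbbk[\Gamma]$ is an affine space. It is the closure of an orbit of the adjoint torus $T_{\mathrm{ad}}$ with root monoid~$\ZZ^+\Sigma^b$. The elements of $\Sigma^b$ are linearly independent and have pairwise non-positive inner products.
\item Let $\alpha\in\Pi\cap\Lambda$, let $\varrho\in\Hom(\Lambda,\ZZ)$ lie outside the span of the coroots, and let $\Sigma'\subset\Sigma^b$. Suppose that $\varrho(\alpha)=1$ and that $\varrho$ and $\alpha^\vee-\varrho$ are non-positive on~$\Sigma'$. Then there is an affine spherical $G$-variety with weight monoid $\{\lambda\in\Lambda\cap\Lambda^+\mid0\le\varrho(\lambda)\le\langle\alpha^\vee,\lambda\rangle\}$ and root monoid $\ZZ^+(\Sigma'\cup\{\alpha\})$.
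\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem~7.27]{ACF}. Part (b) follows from \cite[Theorem~6.9 and Lemma~7.14]{ACF}, because the dual cone of the monoid is generated by $\varrho$, $\alpha^\vee-\varrho$, and the simple coroots. In both parts the root monoid is given by \cite[Theorems~3.1, 3.3, and~7.8]{ACF}; see also~\cite{ACF2}.

\begin{lemma}\label{lem_table}
Let $\alpha\in\Pi\cap\Lambda$ and $\sigma\in\Sigma^b$, and suppose that $c=-\langle\alpha^\vee,\sigma\rangle>0$.
\begin{enumerate}
\item Suppose that $\sigma$ has one node. Then either $\Supp\sigma\cup\{\alpha\}$ is of type $\mathsf B_{r+1}$ \textup($r\ge1$\textup) or $\mathsf D_{r+1}$ \textup($r\ge3$\textup), with $\alpha=\varepsilon_0-\varepsilon_1$, $\sigma=2\varepsilon_1$, and $c=2$; or it is of type $\mathsf F_4$, with $\alpha=\alpha_4$, $\sigma=\alpha_1+2\alpha_2+3\alpha_3$, and $c=3$.
\item Suppose that $\sigma$ has two nodes and $c\ge2$. Then both nodes are positive. Moreover, either $c=2$, or $c=3$ with $\alpha=\alpha_2$ and $\sigma=\alpha_1+\alpha_3$ in a subdiagram of type~$\mathsf C_3$.
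\end{enumerate}
\end{lemma}

\begin{proof}
This is read off from Table~\ref{table}. One uses that $\alpha$ is not adjacent to $\Pi^p$ and that the two conditions on $\Lambda$ in the definition of $\Sigma^b$ apply to~$\alpha$.
\end{proof}

\subsection{Consequences of Kostant's theorem}

We regard $\fu=\fg/(\fn\oplus\fl)$ as an $\fn$-module. For Chevalley--Eilenberg cochains and cohomology of~$\fn$, a subscript $\gamma$ denotes the $L'$-invariants of weight~$\gamma$. For an element $w$ of the Weyl group, the \textit{inversions} of $w$ are the positive roots made negative by~$w^{-1}$, and $|w|$ is their sum.

\begin{lemma}\label{lem_Kostant}
\
\begin{enumerate}
\item If $H^j(\fn)_\gamma\ne0$, then this space is a line and $\gamma=|w|$ with $\ell(w)=j$.
\item Let $j\ge1$ and $H^j(\fn,\fu)_\gamma\ne0$. Then the coefficients of $\gamma$ at the nodes are bounded by those of $|w|$ with $\ell(w)=j+1$, or by those of $|w|+\delta$ with $\ell(w)=j$ and $\delta$ an inversion of~$w$. In particular, $\gamma$ has at most $j+1$ nodes.
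\item If in \textup{(b)} there are exactly $j+1$ nodes, they can be ordered as $\beta_1,\dots,\beta_{j+1}$ so that the coefficient of $\gamma$ at $\beta_i$ is at most $k_i$, where
\[
k_i=1+\sum_{l>i}|\langle\beta_i^\vee,\beta_l\rangle|\,k_l.
\]
In particular, the last coefficient equals~$1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be a simple $\fg$-module with lowest weight~$\mu$. By~\cite{Ko}, $H^j(\fn,V)$ is a multiplicity-free sum of simple $L$-modules with lowest weights of the form $|w|+w\mu$, $\ell(w)=j$. This gives~(a).

In (b), one of $H^j(\fn,\fg)_\gamma$ and $H^{j+1}(\fn,\fn\oplus\fl)_\gamma$ is nonzero. In the first case $\gamma=|w|+w\mu$, where $w\mu$ is zero, a negative root, or an inversion. In the second case, filter $\fn\oplus\fl$ by $L$-stable ideals with trivial action of $\fn$ on the quotients. We get $\gamma=|w|+\delta$, where $\ell(w)=j+1$ and $\delta$ is a weight of $\fn\oplus\fl$.

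In (c) we have $w=s_{\beta_1}\cdots s_{\beta_{j+1}}$, and the $k_i$ are the coefficients of~$|w|$.
\end{proof}

\section{$G$-structures and the Maurer--Cartan equation}\label{sec_MC}

\subsection{The equation}

Consider the Lie algebra $\mathfrak L=(E\otimes\fg)\rtimes\Der E$. Each $\xi\in\fl$ acts on $E$ by an Euler derivation $\xi_E$, and we put $\hat\xi=\xi+\xi_E$. Then
\[
\mathfrak L=(E\otimes\fn)\oplus E\hat\fl\oplus N,\qquad\text{where } N=(E\otimes\fu)\oplus\Der E.
\]
Let $p$ and $\mathrm{pr}$ be the projections to the first and the last summand. The algebra $\fn$ acts $E$-linearly on $N$ by $\xi\cdot y=\mathrm{pr}[\xi,y]$. Let $(C^\bullet,d)$ be the complex of $\hat\fl$-invariant cochains of $\fn$ with values in~$N$. It is the direct sum of the subcomplexes $C^\bullet_\gamma$ of \textit{degree} $\gamma\in\ZZ^+\Pi$, which fit into exact sequences
\begin{equation}\label{eqn_sequence}
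0\to C^\bullet(\fn)_\gamma\otimes(\Der E)_{-\gamma}\to C^\bullet_\gamma\to C^\bullet(\fn,\fu)_\gamma\otimes E_{-\gamma}\to0.
\end{equation}
We write $H^j_\gamma$ for the cohomology of $C^\bullet_\gamma$. Everything in this subsection applies equally to charts and to~$\oE$.

For $\varphi\in C^1$, let $\fh_\varphi$ be the $E$-span of $\hat\fl$ and of all $\xi+\varphi\xi$ with $\xi\in\fn$. It is a subalgebra exactly when the \textit{curvature} $\Omega(\xi,\eta)=(\mathrm{pr}-\varphi p)[\xi+\varphi\xi,\eta+\varphi\eta]$ vanishes. In this case we call $\varphi$ a \textit{solution}. Explicitly,
\begin{equation}\label{eqn_MC}
\Omega(\xi,\eta)=d\varphi(\xi,\eta)+[\varphi\xi,\varphi\eta]-\varphi p\bigl([\xi,\varphi\eta]+[\varphi\xi,\eta]\bigr).
\end{equation}

A \textit{gauge transformation} is an automorphism $g=\exp(\operatorname{ad}\nu)$ of $\mathfrak L$, where $\nu\in E\otimes\fu$ is $\hat\fl$-invariant. It acts on $C^1$ by $\fh_{g\varphi}=g\fh_\varphi$. If $\nu$ has degree~$\gamma$, it changes $\varphi$ by $-d\nu$ and by terms of higher degree. We say that $\varphi$ is \textit{regularizable} at a valuation $v$ if, over some chart, it is gauge equivalent to a cochain with regular values.

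Let $\Xi\subset\ZZ^+\Pi$ be a submonoid. A cochain or a gauge transformation is \textit{supported} on $\Xi$ if all its components have degrees in~$\Xi$. The truncation of a solution supported on $\Xi$ to a face of $\Xi$ is again a solution.

Write $\delta\prec\gamma$ if $\gamma-\delta\in\Xi\setminus\{0\}$. Suppose that $\varphi$ is supported on $\Xi$ and $\Omega_\delta=0$ for all $\delta\prec\gamma$. The Jacobi identity expresses $d\Omega$ by terms containing both $\Omega$ and~$\varphi$, so $\Omega_\gamma$ is a cocycle. Its class $o_\gamma\in H^2_\gamma$, the \textit{obstruction}, depends only on the $\varphi_\delta$ with $\delta\prec\gamma$. It vanishes if and only if $\varphi_\gamma$ can be chosen so that $\Omega_\gamma=0$. Gauge transformations supported on $\Xi$ do not change~$\Omega_\gamma$, since they transport the tensor $\bigwedge^2\fh_\varphi\to\mathfrak L/\fh_\varphi$ and are the identity modulo terms of positive degree.

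\begin{lemma}\label{lem_gauge}
Let $\varphi$ be supported on~$\Xi$.
\begin{enumerate}
\item If $g\varphi$ is supported on $\Xi$, then so is~$g$.
\item If $\varphi$ is regularizable at a non-special valuation, then it is regularizable by a gauge transformation supported on~$\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=g'g''$, where $g''$ is supported on $\Xi$ and $g'$ is an ordered product of factors $\exp(\operatorname{ad}a_\gamma e_\gamma)$ with $\gamma\notin\Xi$. Suppose that $g'\ne1$, and let $\gamma$ have the least height among those with $a_\gamma\ne0$. Then $(g\varphi)_\gamma=-d(a_\gamma e_\gamma)$. If $\gamma$ is not simple, some $\fu$-coefficient of this cochain is a nonzero constant multiple of~$a_\gamma$. If $\gamma$ is simple, its value at $e_{-\gamma}$ is $-a_\gamma h_\gamma$. This proves~(a).

If $g\varphi$ is regular, it follows from the above and Lemma~\ref{lem_Euler} that all these $a_\gamma$ are regular. Multiplying $g$ on the left by the inverses of the corresponding factors keeps $g\varphi$ regular and raises the least height. This proves~(b).
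\end{proof}

For $\alpha\in\Pi\cap\Lambda_\QQ$, write $\partial_\alpha+q_\alpha e_\alpha$ for the part of $\varphi(e_{-\alpha})$ in degrees $\alpha$ and~$2\alpha$. The gauge transformation with $\nu=ue_\alpha$ acts on the pair $(\partial,q)=(\partial_\alpha,q_\alpha)$ by
\begin{equation}\label{eqn_gauge}
(\partial,q)\mapsto(\partial-uh_\alpha,\;q-\partial u-u^2).
\end{equation}
For $f\in E_\lambda$ and $n=\langle\alpha^\vee,\lambda\rangle$ we put
\begin{equation}\label{eqn_D}
D_0f=f,\qquad D_{j+1}f=\partial D_jf-j(n-j+1)\,q\,D_{j-1}f.
\end{equation}
The pair $(\partial,q)$ is called \textit{integrable} if $D_{n+1}f=0$ for all $\lambda$ and all $f\in R_\lambda$. A solution is \textit{integrable} if all its pairs $(\partial_\alpha,q_\alpha)$ are.

\subsection{Solutions versus $G$-structures}

Given a solution~$\varphi$, let $\mathcal A$ be the space of linear maps $a\colon U(\fg)\to E$ such that
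\[
\partial(a(y))=\sum c_i\,a(\xi_iy)\qquad\text{for all }y\in U(\fg)\text{ and }\sum c_i\xi_i+\partial\in\fh_\varphi.
\]
The coproduct of $U(\fg)$ makes $\mathcal A$ a commutative algebra, and $\fg$ acts on it by the derivations $(\xi a)(y)=a(y\xi)$. Put $r(a)=a(1)$.

The projection $\fh_\varphi\to E\otimes(\fg/\fu)$ is bijective. By the Poincar\'e--Birkhoff--Witt theorem for Lie--Rinehart algebras~\cite{Ri}, restriction therefore identifies $\mathcal A$ with $\Hom(U(\fu),E)$. In particular, $r$ identifies $\mathcal A^{\fu}$ with $E$ as an $\fl$-algebra. A gauge transformation identifies the locally $\fu$-nilpotent parts of the two algebras, by left translation by $\exp\nu$, and is the identity on~$E$. The same construction works over any ring that contains the coefficients of $\varphi$ and is stable under the derivations involved.

\begin{proposition}\label{prop_MC}
The $G$-structures on $Y$ are in bijection with the gauge classes of integrable solutions that are regularizable at every non-special valuation defined by a $T$-stable prime divisor of~$Y$. The class of $A$ contains a solution supported on $\Xi$ if and only if $\Xi_A\subset\Xi$.
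\end{proposition}

\begin{proof}
Let $A$ be a $G$-structure, and let $0\ne f\in R_\lambda$ with $\lambda$ positive on the coroots of all nodes. By the local structure theorem (\cite{BLV}, \cite[\S\,4]{Tim}), the ideal generated by $\fn f$ is the kernel of an $L$-equivariant retraction $r\colon A_f\to R_f$, and $A_f\simeq\Bbbk[P_u]\otimes R_f$.

For any $L$-equivariant retraction $r\colon A\otimes_RE\to E$, consider the map
\[
\mathfrak L\to\Der(A,E),\qquad c\xi+\partial\mapsto c\,r\xi-\partial r.
\]
It is bijective on $N$, and its kernel is a subalgebra containing~$\hat\fl$. So the kernel is $\fh_\varphi$ for a solution~$\varphi$. Two retractions differ by an $L$-fixed point of $P_u(E)$, so the gauge class of $\varphi$ depends only on~$A$. The map $a\mapsto(y\mapsto r(ya))$ identifies $A$ with $U(\fg)R\subset\mathcal A$, so this class determines~$A$. We have $r(e_{-\alpha}^jf')=D_jf'$ for homogeneous $f'\in E$, hence $\varphi$ is integrable.

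Let $v$ be the valuation of a $T$-stable prime divisor. If for some node $\beta$ all homogeneous elements of $R$ not vanishing on the divisor have weights orthogonal to~$\beta$, then $v$ is proportional to~$\beta^\vee$. So for non-special $v$ we can take $v(f)=0$. The resulting $\varphi$ is defined over $R_f$ and is regular at~$v$.

Conversely, let $\varphi$ be a solution as in the statement. For $f\in R_\lambda$, a node $\alpha$, and $n=\langle\alpha^\vee,\lambda\rangle$, the vector $e_{-\alpha}^{n+1}f\in\mathcal A$ is $\fu$-invariant, so it lies in $E_{\lambda-(n+1)\alpha}$. It vanishes for weight reasons if $\alpha\notin\Lambda_\QQ$, and it equals $D_{n+1}f=0$ otherwise. Thus $A=U(\fg)R$ is a rational $G$-module. Let $y\in E$ be a highest weight vector in~$A\cdot A$. Its weight is dominant, so $y$ is regular along the special divisors. For a non-special divisor, make $\varphi$ regular and perform the construction of $\mathcal A$ over~$\cO$. This gives a $\fg$-stable subalgebra containing $R$ whose $\fu$-invariants are~$\cO$, so $y\in\cO$. As $R$ is normal, $y\in R$. Hence $A$ is a $G$-structure, and its solution is~$\varphi$.

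It remains to prove the last assertion. Write the multiplication of $A$ as $\sum m_\gamma$, where $m_\gamma$ lowers the highest weight by~$\gamma$. The torus $T_{\mathrm{ad}}$ rescales $m_\gamma$ and $\varphi_\gamma$ by the same character. Apply the local structure theorem to $A\otimes\Bbbk[\Xi_A]$ with the multiplication $\sum z^\gamma m_\gamma$. The result is the solution $\sum z^\gamma\varphi_\gamma$ with coefficients in $R_f[\Xi_A]$, so this $\varphi$ is supported on~$\Xi_A$. Conversely, if $\varphi$ is supported on~$\Xi$, the construction of $\mathcal A$ over $E[\Xi]$ from $\sum z^\gamma\varphi_\gamma$ shows that $\sum z^\gamma m_\gamma$ is defined over $E[\Xi]$. Thus $\Xi_A\subset\Xi$.
\end{proof}

In particular, $\Xi_A$ is finitely generated.

\subsection{Solutions attached to $\Sigma^b$}

Apply Proposition~\ref{prop_MC} to a point of the open orbit in Theorem~\ref{thm_ACF}(a). We get a solution $\sum\chi^{-\gamma}\Phi_\gamma$ over $\Bbbk[\Lambda]$, supported on $\ZZ^+\Sigma^b$, where the $\Phi_\gamma$ take values in $\fu\oplus\Hom(\Lambda,\Bbbk)$. For any family $t=(t_\sigma)_{\sigma\in\Sigma^b}$ with $t_\sigma\in E_{-\sigma}$, substitution gives a solution $\Phi(t)=\sum t^\gamma\Phi_\gamma$ over~$E$.

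\begin{proposition}\label{prop_b}
\
\begin{enumerate}
\item Let $\varphi$ be an integrable solution with $\partial_\alpha\in Eh_\alpha$ for all~$\alpha$. Then $\varphi$ is gauge equivalent to $\Phi(t)$ for a unique~$t$. If $\varphi$ is supported on~$\Xi$, then $t_\sigma=0$ for $\sigma\notin\Xi$.
\item The solution $\Phi(t)$ is integrable. It is regularizable at a non-special valuation $v$ if and only if $v(t_\sigma)\ge0$ for all~$\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eqn_D}, a pair $(0,q)$ is integrable if and only if $q=0$ or $\alpha^\vee$ is even on~$\Lambda$. In that case $D_{n+1}$ kills all of $E_\lambda$ for dominant~$\lambda$. In particular, $\Phi(t)$ is integrable.

(a) We may assume that all $\partial_\alpha$ vanish. Put $\Gamma=\Lambda\cap\Lambda^+$. As in the proof of Proposition~\ref{prop_MC}, $U(\fg)F[\Gamma]\subset\mathcal A$ is a $G$-algebra, and $G$ fixes~$F$. So it is an $F$-point of $\mathrm M_\Gamma$. The universal multiplication on this affine space is $\sum z^\gamma m_\gamma$, with solution $\sum z^\gamma\chi^{-\gamma}\Phi_\gamma$. This gives the existence and uniqueness of~$t$. If $t_\sigma\ne0$, then $\sigma$ lies in the root monoid of our algebra, hence in~$\Xi$.

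(b) For $\sigma\in\Sigma^b$ the cocycle $\chi^{-\sigma}\Phi_\sigma$ is not a coboundary, since otherwise it could be removed by a gauge transformation and $\sigma$ would not lie in the root monoid. As $H^1(\fn)_\sigma=0$, the class of $\Phi_\sigma$ in $H^1(\fn,\fu)_\sigma$ is nonzero. The class of $t_\sigma\Phi_\sigma$ is not changed by gauge transformations supported on $\ZZ^+\Sigma^b$. It remains to apply Lemma~\ref{lem_gauge}(b).
\end{proof}

\section{Structures attached to a simple root}\label{sec_alpha}

In this section we fix $\alpha\in\Pi\cap\Lambda$.

\subsection{The two types of $\alpha$-structures}

\begin{definition}
An \textit{$\alpha$-structure} on $Y$ is a class, modulo~\eqref{eqn_gauge}, of integrable pairs $(\partial,q)\in(\Der E)_{-\alpha}\times E_{-2\alpha}$ with $\partial\notin Eh_\alpha$.
\end{definition}

Since $C^2$ vanishes in degrees proportional to~$\alpha$, a pair $(\partial,q)$ is the same thing as a solution supported on~$\ZZ^+\alpha$. We also allow representatives defined over~$\oE$. Let
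\[
\mathcal R=\{u\in\oE_{-\alpha}\mid\partial u+u^2=q\}
\]
be the set of solutions of the Riccati equation. The transformation~\eqref{eqn_gauge} translates $\mathcal R$ by~$-u$.

\begin{proposition}\label{prop_types}
Every $\alpha$-structure is of one of the following two types.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{Toric type.} There are $x\in E_{-\alpha}\setminus\{0\}$ and distinct $\varrho_1,\varrho_2\in\Hom(\Lambda,\ZZ)$, non-negative on the weights of~$R$, with $\varrho_1+\varrho_2=\alpha^\vee$ and $\varrho_i(\alpha)=1$. The structure is represented by $(x\varrho_1,0)$, for which $\mathcal R=\{x,0\}$, and by $(-x\varrho_2,0)$.
\item \textup{Conic type.} Let $C\subset\oE$ be spanned by the homogeneous elements killed by $\partial$ and~$h_\alpha$. There are $x_1,x_2\in\oE_{\alpha/2}$, algebraically independent over~$C$, such that $R\subset C[x_1,x_2]$. The structure is represented by $(x\varrho,0)$, where $x=1/(x_1x_2)$ and $\varrho=x_1\,\partial/\partial x_1$. The set $\mathcal R$ consists of all $\partial\ell/\ell$, where $\ell$ is a nonzero linear form in $x_1,x_2$ over the algebraically closed field~$C_0$.
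\end{enumerate}
\end{proposition}

\begin{proof}
For $0\ne f\in R_\lambda$ write
\[
\sum_j D_jf\,X^j/j!=f\prod_{i=1}^n(1+u_iX),\qquad u_i\in\oE_{-\alpha},
\]
and call the $u_i$ the \textit{roots} of~$f$. In particular,
\begin{equation}\label{eqn_roots}
\partial f/f=u_1+\ldots+u_n.
\end{equation}
The polynomial above is $r(\exp(Xe_{-\alpha})f)$. So \eqref{eqn_gauge} acts on it as a unipotent element of $\SL_2$ acts on binary forms, and replaces $u_i$ by $u_i-u$.

If $0$ is a root and $D_jf$ is the last nonzero term, then $j<n$, and the formula~\eqref{eqn_D} for $D_{j+2}f$ gives $q=0$. By covariance, all roots lie in~$\mathcal R$. As $\partial\notin\oE h_\alpha$, it follows from \eqref{eqn_roots} that at least two different roots occur. Taking a product, we find an $f$ with two different roots. Note also that
\begin{equation}\label{eqn_difference}
\partial(u-u')=-(u+u')(u-u')\qquad\text{for }u,u'\in\mathcal R.
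\end{equation}

\textit{Case}~1: $|\mathcal R|=2$. Choose a representative with $\mathcal R=\{x,0\}$. By~\eqref{eqn_roots}, every element of $R_\lambda$ is an eigenvector of $x^{-1}\partial$ with eigenvalue in $\{0,\dots,n\}$. So $x^{-1}\partial$ is an Euler derivation~$\varrho_1$, and \eqref{eqn_difference} gives $\varrho_1(\alpha)=1$. Put $\varrho_2=\alpha^\vee-\varrho_1$. We have $\varrho_1\ne\varrho_2$ because $\partial\notin\oE h_\alpha$. Hence no automorphism of $\oE$ over $E$ exchanges the two Riccati solutions, and $x\in E$.

\textit{Case}~2: $\mathcal R$ contains distinct elements $u_1,u_2,u_3$. Define $x_1,x_2$ by
\[
x_1^2=\frac{u_2-u_3}{(u_1-u_2)(u_1-u_3)},\qquad x_1x_2(u_1-u_2)=1.
\]
By \eqref{eqn_difference}, $\partial x_i=u_ix_i$. Thus $\partial(x_1/x_2)\ne0$, and $x_1,x_2$ are algebraically independent over~$C$. For $u\in\mathcal R\setminus\{u_2\}$, the element $\kappa=(u-u_1)x_1/((u-u_2)x_2)$ lies in~$C_0$, and $u=\partial\ell/\ell$ for $\ell=x_1-\kappa x_2$. Conversely, every $\partial\ell/\ell$ lies in $\mathcal R$ since $\partial^2\ell=q\ell$. By~\eqref{eqn_roots}, each homogeneous $f\in R$ is a product of linear forms and an element of~$C$. Finally, $\partial-u_2h_\alpha=x\varrho$.
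\end{proof}

For the conic type, let $E^+\supset E$ be the ring of homogeneous fractions of $C[x_1,x_2]$. The pair $x_1,x_2$ may be replaced by its image under any element of $\SL_2(C_0)$. The ring $E^+$ and the set of valuations $\ord_\ell$ are stable under the automorphisms of $\oE$ over~$E$.

\subsection{Colors and invariant valuations}

\begin{definition}
Fix an $\alpha$-structure. Its \textit{$\alpha$-colors} are the central valuations $\varrho_1,\varrho_2$ for the toric type, and the restrictions to $E$ of the valuations $\ord_\ell$ for the conic type. A valuation $v$ is \textit{$\alpha$-invariant} if $v(u-u')\ge0$ for all $u,u'\in\mathcal R$.
\end{definition}

For both types, the $\alpha$-colors are the valuations $v_u$ with $u\in\mathcal R$, where $v_u(f)$ is the multiplicity of $u$ as a root of~$f$. They are never special. Indeed, for the conic type they are not central. For the toric type, a special $\varrho_i$ would be a positive multiple of a simple coroot, hence equal to $\alpha^\vee/2$, contrary to $\varrho_1\ne\varrho_2$.

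A central $\alpha$-color has $v(\alpha)=1$, and a central $\alpha$-invariant valuation has $v(\alpha)\le0$.

\begin{lemma}\label{lem_regular}
An $\alpha$-structure is regularizable at $v$ if and only if $v$ is an $\alpha$-color or is $\alpha$-invariant. If $(\partial,q)$ is regular and $v$ is not an $\alpha$-color, then $v\ge0$ on~$\mathcal R$.
\end{lemma}

\begin{proof}
The representatives $(x\varrho_1,0)$ and $(x\varrho,0)$ are regular at $\varrho_1$ and $\ord_{x_1}$, respectively. If $v$ is $\alpha$-invariant, apply \eqref{eqn_gauge} with $u=\partial f/(nf)$, where $f\in R_\lambda$ and $n>0$. This $u$ is the mean of the roots of~$f$, so now $v\ge0$ on~$\mathcal R$. Then $\partial$ is logarithmic by~\eqref{eqn_roots}, and $q$ is regular by the Riccati equation.

Conversely, let $(\partial,q)$ be regular, and let $u\in\mathcal R$ have $v(u)<0$. The equality $\partial u/u=-u+q/u$ shows that $\partial$ is not logarithmic. By~\eqref{eqn_leading}, it also gives $v(u)=-1$ and $v(u-b)>-1$. If $u'$ were a second such element, then $v(u-u')>-1$, whereas \eqref{eqn_leading} and \eqref{eqn_difference} would give $v(u-u')=-2$. So $u$ is unique. Comparing the polar parts in \eqref{eqn_roots} now yields $v=v_u$.
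\end{proof}

\begin{lemma}\label{lem_negative}
Let $s\ne0$ be a function or a polyvector on $E$ of weight $\lambda$ that is regular at all $\alpha$-colors. Put $n=\langle\alpha^\vee,\lambda\rangle$.
\begin{enumerate}
\item If $s$ is a function, then $n\ge0$, and $\partial s=0$ when $n=0$.
\item In general, $n\ge-2$. If $n=-2$ and the type is toric, then $\varrho_1(\lambda)=\varrho_2(\lambda)=-1$. If $n=-2$ and the type is conic, then $s=\frac\partial{\partial x_1}\wedge\frac\partial{\partial x_2}\wedge s'$ for a polyvector $s'$ on~$C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the toric type, regularity gives $\varrho_i(\lambda)\ge0$ for a function and $\varrho_i(\lambda)\ge-1$ for a polyvector. For the conic type, evaluate $s$ on $j$ of the elements $x_1,x_2$ and on homogeneous elements of~$C$. The result has no poles, so it is a binary form of degree $n+j$, and $j\le2$.
\end{proof}

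\begin{proposition}\label{prop_necessary}
Let $\varphi$ be a solution attached to a $G$-structure $A$, and suppose that $\partial_\alpha\notin Eh_\alpha$. Then $\varphi$ is regularizable at every $\alpha$-color.
\end{proposition}

\begin{proof}
Let $Q=MQ_u$ be the parabolic subgroup attached to $\Pi^p\cup\{\alpha\}$, and put $Z=\Spec A^{Q_u}$. By the local structure theorem, $\Spec A\to Z$ is a $Q_u$-torsor over a dense $M$-stable open subset. The group $L'$ acts trivially on~$Z$. Some element of $R$ has two different roots, so the general stabilizer in $M/L'$ contains no nontrivial unipotent element and is therefore reductive. By Rosenlicht's theorem, we can shrink our $M$-stable open subset so that it becomes affine.

An equivariant torsor under a unipotent group over an affine $M$-variety has an $M$-equivariant section. Composing the pullback by this section with $r$, we obtain a retraction for which $\varphi(e_{-\alpha})=\partial+qe_\alpha$, with no further terms.

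Now pass to a chart of the given $\alpha$-color and to the representative of Proposition~\ref{prop_types} that is regular there. Then $\varphi(e_{-\alpha})=\partial$, where $\partial$ is regular and $\partial\varpi$ is a unit. The equation $\Omega(e_{-\alpha},\xi)=0$ reads
\[
[\partial,\varphi\xi]=\varphi[e_{-\alpha},\xi]-\mathrm{pr}[e_{-\alpha},\varphi\xi].
\]
Suppose that the maximal pole order of the values of $\varphi$ is $k\ge1$, attained at~$\xi$. Then the left-hand side has a pole of order $k+1$, and the right-hand side has a pole of order at most~$k$. So $\varphi$ is regular.
\end{proof}

\section{Affine $G$-varieties with a prescribed algebra of $U$-invariants}\label{sec_main}

\subsection{Admissible data}

\begin{definition}\label{def_datum}
A \textit{datum} for $Y$ consists of a subset $\Sigma^a\subset\Pi\cap\Lambda$, an $\alpha$-structure for each $\alpha\in\Sigma^a$, and an element $t_\sigma\in E_{-\sigma}$ for each $\sigma\in\Sigma^b$. Its set of \textit{roots} is $\Sigma=\Sigma^a\cup\{\sigma\mid t_\sigma\ne0\}$.

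Let $\mathcal V$ consist of all $\alpha$-colors with $\alpha\in\Sigma^a$ and of all non-special valuations defined by $T$-stable prime divisors of~$Y$. The datum is \textit{admissible} if every $v\in\mathcal V$ satisfies the following conditions:
\begin{enumerate}[label=\textup{(AD\arabic*)}]
\item $v(t_\sigma)\ge0$ for all $\sigma\in\Sigma^b$;
\item for every $\beta\in\Sigma^a$, the valuation $v$ is a $\beta$-color or is $\beta$-invariant.
\end{enumerate}
\end{definition}

Let $A$ be a $G$-structure. Choose a solution $\varphi$ in its class supported on the cone $\QQ^+\Xi_A$. The truncation of $\varphi$ to an extremal ray is an integrable solution. By Lemma~\ref{lem_gauge}(a), its gauge class does not depend on~$\varphi$. By the last assertion of Proposition~\ref{prop_MC}, it is not gauge equivalent to zero. So by Proposition~\ref{prop_b}(a) it is either an $\alpha$-structure or the class of $\Phi(t)$ with a single nonzero~$t_\sigma$. Collecting these over all extremal rays, and setting the remaining $t_\sigma$ equal to zero, we obtain the \textit{datum of~$A$}.

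\begin{theorem}\label{thm_main}
Let $Y$ be a normal irreducible affine $T$-variety with dominant weights. The map sending a $G$-structure to its datum is a bijection between the $G$-structures on $Y$ and the admissible data for~$Y$.
\end{theorem}

The datum of $A$ is admissible. Indeed, $\varphi$ is regularizable at all $v\in\mathcal V$ by Propositions~\ref{prop_MC} and~\ref{prop_necessary}. By Lemma~\ref{lem_gauge}(b), the same holds for its truncations. Conditions (AD1) and (AD2) then follow from Proposition~\ref{prop_b}(b) and Lemma~\ref{lem_regular}.

For the rest of this section we fix an admissible datum. We have to show that it comes from exactly one $G$-structure.

By (AD1) and Lemma~\ref{lem_negative}(a), $\langle\alpha^\vee,\sigma\rangle\le0$ for $\alpha\in\Sigma^a$ and $\sigma\in\Sigma\setminus\Sigma^a$. Together with Theorem~\ref{thm_ACF}(a), this shows that distinct elements of $\Sigma$ have non-positive inner products. Hence $\Sigma$ is linearly independent. We say that $\gamma\in\QQ^+\Sigma$ \textit{involves} the roots that occur in it with a nonzero coefficient. We call $\gamma$ \textit{mixed} if it involves a root of $\Sigma^a$ and at least one other root. The datum prescribes the solution in all degrees that are not mixed.

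\subsection{Pairs of simple roots}

\begin{proposition}\label{prop_orthogonal}
If $\alpha,\beta\in\Sigma^a$ are orthogonal, then $[\partial_\alpha,\partial_\beta]\in Eh_\alpha+Eh_\beta$.
\end{proposition}

\begin{proof}
The trivector $\tau=h_\alpha\wedge h_\beta\wedge[\partial_\alpha,\partial_\beta]$ has weight $-\alpha-\beta$ and does not depend on the representatives. It is therefore regular at all $v\in\mathcal V$. Assume that $\tau\ne0$.

\textit{Case}~1: one of the structures, say that of~$\alpha$, is of toric type. Lemma~\ref{lem_negative}(b) gives $\varrho_1(\beta)=\varrho_2(\beta)=0$. So no $\beta$-color is an $\alpha$-color, and by (AD2) the function $x$ is regular at all $\beta$-colors. Lemma~\ref{lem_negative}(a) gives $\partial_\beta x=0$. Then $[x\varrho_1,\partial_\beta]=0$, a contradiction.

\textit{Case}~2: both structures are of conic type. We have $h_\alpha\wedge\partial_\alpha=\frac\partial{\partial x_2}\wedge\frac\partial{\partial x_1}$, and $h_\beta$ is a nonzero derivation of~$C$ with $h_\beta\wedge\tau=0$. Applying Lemma~\ref{lem_negative}(b) to $\alpha$ and to $\beta$, we get
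\[
\tau=c\,h_\alpha\wedge h_\beta\wedge\partial_\alpha=c'\,h_\alpha\wedge h_\beta\wedge\partial_\beta,\qquad \partial_\alpha c=\partial_\beta c'=0,\quad cc'\ne0.
\]
After changing the representative, $\partial_\beta=g\partial_\alpha+bh_\alpha$ with $g=c/c'$. Computing the bracket gives $c=\partial_\alpha g+2b$. Since $c'=c/g$ has weight~$-\alpha$,
\[
0=\partial_\beta c'=-c'\,\partial_\alpha g-2bc'=-cc',
\]
a contradiction.
\end{proof}

Now let $\alpha,\beta\in\Pi\cap\Lambda$ be adjacent. In degree $\alpha+\beta$, a cochain has the form
\[
e_{-\alpha}\mapsto c_1e_\beta,\qquad e_{-\beta}\mapsto c_2e_\alpha,\qquad e_{-\alpha-\beta}\mapsto\text{a derivation}.
\]
The equation $\Omega_{\alpha+\beta}=0$ determines the derivation and leaves $c_1,c_2$ arbitrary. Modulo gauge transformations of degree $\alpha+\beta$ there remains one function $c=\kappa c_2-\kappa'c_1\in E_{-\alpha-\beta}$, where $\kappa,\kappa'$ are nonzero structure constants. The transformations with $\nu=ue_\alpha$ and $\nu=ue_\beta$ act on it by
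\begin{equation}\label{eqn_c}
c\mapsto c-\kappa\,\partial_\beta u\qquad\text{and}\qquad c\mapsto c+\kappa'\,\partial_\alpha u,
\end{equation}
respectively.

Let $v$ be a non-special valuation at which the pairs $(\partial_\alpha,q_\alpha)$ and $(\partial_\beta,q_\beta)$ are regularizable. We say that $c$ is \textit{good} at $v$ if it becomes regular when both pairs are made regular. By Lemma~\ref{lem_Euler}, two regular representatives differ by a regular~$u$, so this does not depend on their choice.

Suppose that $\alpha\in\Sigma^a$ and $\langle\alpha^\vee,\beta\rangle=-1$. The difference of two choices of $c$ is not changed by~\eqref{eqn_c}, and its weight pairs to $-1$ with~$\alpha^\vee$. So Lemma~\ref{lem_negative}(a) shows that
\begin{equation}\label{eqn_unique}
\text{at most one choice of $c$ is good at all $\alpha$-colors.}
\end{equation}

\begin{proposition}\label{prop_adjacent}
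If $\alpha,\beta\in\Sigma^a$ are adjacent, then there is a choice of $c$ that is good at all $v\in\mathcal V$.
\end{proposition}

\begin{proof}
We may assume that $\langle\alpha^\vee,\beta\rangle=-1$.

\textit{Case}~1: the $\alpha$-structure is of toric type. By (AD2), $\varrho_i(\beta)\le1$, and these two numbers add up to~$-1$. So we may assume that $\varrho_1(\beta)\in\{0,1\}$. Every $c$ is good at a central valuation with $v(\alpha+\beta)\le0$, in particular at~$\varrho_2$. The representative $\partial_\alpha=x\varrho_1$ is regular at all other $v\in\mathcal V$.

If $\varrho_1(\beta)=0$, then $\partial_\alpha$ kills $\oE_{-\beta}$. So the choice $c=0$ does not depend on the representative of the $\beta$-structure, and it is good everywhere.

If $\varrho_1(\beta)=1$, then $\varrho_1$ is a $\beta$-color, and the $\beta$-structure has a representative $(x'\varrho_1,0)$. This is regular at all $v\in\mathcal V$ except $\beta^\vee-\varrho_1$, which is negative on $\alpha+\beta$. Again $c=0$ is good everywhere.

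\textit{Case}~2: the $\alpha$-structure is of conic type. Choose a homogeneous $y\in C$ whose weight pairs to $1$ with~$\beta^\vee$; a rational multiple of $\alpha+2\beta$ is such a weight. Let $(\eta,q)$ be the representative of the $\beta$-structure over $E^+$ with $\eta y=0$. Since $y$ is a unit at every $\ord_\ell$, this representative is regular at all of them. Thus $\eta$ maps $C$ to linear forms, and $\eta x_1$, $\eta x_2$, $q$ are quadratic forms.

It follows that $\eta x$ is a $C$-linear combination of $x_1x_2^{-2}$, $x_2^{-1}$, $x_1^{-1}$, $x_2x_1^{-2}$. Let $[\eta x]$ be the sum of the first two terms. For the representatives $\partial_\alpha=x\varrho$ and $\partial_\beta=\eta$ we put
\begin{equation}\label{eqn_c_formula}
c=\kappa\,[\eta x].
\end{equation}
Both $x\varrho$ and $c$ are regular at all $\ord_\ell$ other than $\ord_{x_2}$. At $\ord_{x_2}$ the regular representative is obtained with $u=x$, and $c-\kappa\,\eta x$ is regular there. So $c$ is good at all $\ord_\ell$. By the argument for~\eqref{eqn_unique}, it is the only such choice over~$E^+$. Hence it comes from a choice over~$E$. For the same reason, \eqref{eqn_c_formula} holds for every choice of $x_1,x_2$, and also after a gauge transformation of $\eta$ by a linear form.

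Let $v\in\mathcal V$ not be an $\alpha$-color. Then $v$ is $\alpha$-invariant, so $v(x)\ge0$. We choose $x_1,x_2$ so that the value of every binary form is the minimum of the values of its monomials. This is clearly possible if $v$ is trivial on~$C_0$. Otherwise, since $v$ is divisorial, the extension $C_0(x_1/x_2)\supset C_0$ is residually transcendental, and such a valuation is a Gauss valuation in a suitable coordinate. With this choice, $\varrho$ is logarithmic.

Let $(\eta_0,q_0)$ be a representative of the $\beta$-structure that is regular at~$v$. Then $\eta=\eta_0-uh_\beta$ and $q=q_0-\eta_0u-u^2$, where $u=\eta_0y/y$. For the representatives $x\varrho$ and $\eta_0$ our function is
\[
c_0=\kappa[\eta x]-\kappa'x\varrho(u).
\]
It suffices to show that $v(c_0)>-1$. Indeed, by Lemma~\ref{lem_regular}, passing from $x\varrho$ to a regular representative in a chart changes $c_0$ by a multiple of $\eta_0u'$ with $v(u')\ge0$. By \eqref{eqn_leading}, $v(\eta_0u')>-1$, and values in a chart are integers.

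The inequality is clear if $\eta_0$ is logarithmic. Otherwise let $b$ be as in \eqref{eqn_leading} for~$\eta_0$, and put $a=v(y)$. For homogeneous $z$ of weight $\mu$ put $\theta(z)=v(z)-a\langle\beta^\vee,\mu\rangle$. Modulo terms of value $>-1$ we have
\[
u\equiv ab,\qquad \eta z/z\equiv\theta(z)b,
\]
and modulo terms of value $>-2$ we have $q\equiv a(1-a)b^2$. In particular $v(c_0)\ge v(x)-1$, so we may assume that $v(x)=0$. As $v$ is not special, $\theta$ is not identically zero on~$E$. So the initial form $\overline b$ of $b$ is a rational function of $x_1,x_2$ over the associated graded ring of~$C$.

We claim that $a=0$ or $\overline b$ is a linear form. Assume the contrary. Since $q$ is a polynomial, $a=1$. Since $\theta(z)\overline b\,\overline z$ is a polynomial for $z\in C$ and for $z=x_1,x_2$, the function $\theta$ vanishes on $C$ and on one of the~$x_i$, say on~$x_2$. Then $\theta(x_1)=\theta(x_1x_2)=-\langle\beta^\vee,\alpha\rangle>0$. So $\overline bx_1$ is a polynomial, and $\overline b$ contains the monomial $x_2^2/x_1$. This term has the same weight and value as~$b$, whence $\theta(b)=-\theta(x_1)<0$. But $b$ has weight $-\beta$, so $\theta(b)=-1+2=1$. This proves the claim.

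By the claim, after a gauge transformation of $\eta$ by a linear form we have $v(u)>-1$. Then $\eta x/x\equiv v(x)b=0$, and $v(c_0)>-1$.
\end{proof}

\subsection{Cohomology in mixed degrees}

\begin{lemma}\label{lem_H1}
Let $\gamma\in\Lambda\cap\ZZ\Pi$ be mixed.
\begin{enumerate}
\item $H^1_\gamma=0$, unless $\gamma=\alpha+\beta$ with $\alpha\in\Sigma^a$, $\beta\in\Pi$, and $\langle\alpha^\vee,\beta\rangle=-1$. If such a $\gamma$ lies in $\ZZ^+\Sigma$, then $\beta\in\Sigma^a$.
\item Suppose that $\gamma\in\ZZ^+\Sigma$ and $H^2(\fn)_\gamma=\Bbbk\omega\ne0$. Then $\gamma=\alpha+s_\alpha\beta$ with $\alpha\in\Sigma^a$ and $\beta\in\Pi$, and $\beta\in\Sigma^a$ if $\alpha\perp\beta$. The image of the connecting map of \eqref{eqn_sequence} in $\omega\otimes(\Der E)_{-\gamma}$ is $\omega\otimes E_{-\gamma}I_\gamma$. Here $I_\gamma=\Bbbk h_\alpha+\Bbbk h_\beta$ if $\alpha\perp\beta$, and otherwise $I_\gamma$ is spanned by the Euler derivation $\gamma^\sharp=(\gamma,\cdot\,)$.
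\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $H^1(\fn)_\gamma=0$, the space $H^1_\gamma$ is the kernel of the connecting map on $H^1(\fn,\fu)_\gamma\otimes E_{-\gamma}$. By Lemma~\ref{lem_Kostant}, we may assume that $\gamma$ has two nodes $\beta_1,\beta_2$, with coefficient $1$ at $\beta_2$ and at most $1+|\langle\beta_1^\vee,\beta_2\rangle|$ at~$\beta_1$. Then $\gamma=n\alpha+m\sigma$ with $\alpha\in\Sigma^a$ and $\sigma\in\Sigma$. Let $\beta$ be the node other than~$\alpha$. A cocycle in $C^1(\fn,\fu)_\gamma$ is determined by its values at $e_{-\alpha}$ and~$e_{-\beta}$.

\textit{Case}~1: $\gamma=\alpha+\beta$. If $\alpha\perp\beta$, the two basic cocycles are sent to $\pm h_\alpha$ and $\pm h_\beta$, which are independent. Otherwise $\sigma$ is $\beta$ or~$2\beta$. In the first case we may take $\alpha$ to be at least as long as~$\beta$. In the second, $\alpha$ is long by Lemma~\ref{lem_table} and $\gamma\notin\ZZ^+\Sigma$. This is the exception.

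\textit{Case}~2: $\gamma=\beta_2+k\beta_1$ with $k\ge2$. A cocycle vanishes at $e_{-\beta_2}$, so the cocycles form at most a line, and there are none unless $\gamma-\beta_1$ is a root. If $\gamma$ is a root, the line is spanned by~$de_\gamma$. Otherwise $\gamma=|s_{\beta_1}s_{\beta_2}|$, and $H^2(\fn)_\gamma$ is spanned by a cocycle~$\omega$. Identify $\fu$ with $\fn^*$ by the invariant form. The line is then spanned by $\psi\colon\xi\mapsto\omega(\xi,\cdot\,)$. Pairing $[\xi,\psi\eta]-[\eta,\psi\xi]$ with an element $h$ of the Cartan subalgebra gives $\gamma(h)\,\omega(\xi,\eta)$. So the connecting map sends $\psi$ to $\pm\omega\otimes\gamma^\sharp\ne0$.

\textit{Case}~3: $\Supp\gamma$ meets~$\Pi^p$. If $\sigma$ had two nodes, it would be of type $\mathsf C_r$ with $\alpha=\alpha_1$ and $m\in\ZZ$, and both coefficients would exceed~$1$. So $\beta$ is the only node of $\sigma$, and $m\sigma\in\ZZ\Pi$. By Lemma~\ref{lem_table}(a) and Table~\ref{table}, there are two possibilities.

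The first is $\gamma=\varepsilon_0+\varepsilon_1$. Then $\gamma-\alpha$ is not a root, and the cocycles are spanned by~$de_\gamma$. The second is that $m\sigma=\alpha_1+\ldots+\alpha_r$ has type $\mathsf B_r$, $r\ge2$. Then $\gamma-\beta$ is not a root, and $\gamma-\alpha$ is a short root whose root vector is not $L'$-invariant. So there are no nonzero cocycles.

(b) By Lemma~\ref{lem_Kostant}(a), $\gamma=|s_\alpha s_\beta|=\beta+(1-\langle\alpha^\vee,\beta\rangle)\alpha$. If $\alpha\perp\beta$, both roots lie in $\Sigma^a$ because $\gamma$ is mixed. Let them be adjacent, and assume that $\alpha\notin\Sigma^a$. Then $\gamma$ involves $\beta$ and~$2\alpha$. But then $\langle\alpha^\vee,\beta\rangle$ is even and the coefficient of $\alpha$ is odd, a contradiction. The image of the connecting map was found in Cases 1 and~2.
\end{proof}

\begin{lemma}\label{lem_H2}
Let $\gamma\in\ZZ^+\Sigma$ be mixed. Suppose that $H^2(\fn,\fu)_\gamma\ne0$ and $\langle\alpha^\vee,\gamma\rangle\le0$ for all $\alpha\in\Sigma^a$. Then $\gamma$ involves exactly one root $\alpha\in\Sigma^a$. Moreover, put $c_\sigma=-\langle\alpha^\vee,\sigma\rangle$ for the other roots $\sigma$ involved in~$\gamma$. Then either $\sum c_\sigma\le2$, or $\gamma=\alpha+m\sigma$ with $c_\sigma=3$.
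\end{lemma}

\begin{proof}
By Lemma~\ref{lem_Kostant}, $\gamma$ has at most three nodes and so involves at most three roots. At least one of them, $\sigma$, lies outside~$\Sigma^a$, since $(\gamma,\gamma)>0$.

\textit{Case}~1: $\gamma=n\alpha+n'\alpha'+m\sigma$ with $\alpha,\alpha'\in\Sigma^a$. We show that this is impossible. The nodes of $\gamma$ are $\alpha$, $\alpha'$, and the only positive node $\beta$ of~$\sigma$. They lie in one component of the Dynkin diagram, since otherwise $\gamma$ would be positive on $\alpha^\vee$ or~$\alpha'^\vee$.

Suppose that $\sigma$ has a second node, say~$\alpha$. Then $\sigma\perp\alpha$, so $\alpha'$ is joined to $\alpha$, necessarily by a simple bond. The hypothesis gives $2n\le n'$ and $2n'\le n+m$. So all three coefficients exceed~$1$, contrary to Lemma~\ref{lem_Kostant}(c).

Thus $\sigma$ has one node. It is adjacent to one of $\alpha,\alpha'$, say to~$\alpha$. By Lemma~\ref{lem_table}(a), $\alpha=\varepsilon_0-\varepsilon_1$ and $\sigma=2\varepsilon_1$, and $\alpha'$ is joined to $\alpha$ by a simple bond. The hypothesis gives $2n'\le n$ and $2n\le n'+2m$. In Lemma~\ref{lem_Kostant}(c) the order of the nodes must be $\beta,\alpha,\alpha'$. Hence $n'=1$, $n=2$, and $4\le2m\le1+2|\langle\beta^\vee,\alpha\rangle|$. This leaves only $\gamma=\alpha_1+2\alpha_2+4\alpha_3$ in type~$\mathsf B_3$.

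For this $\gamma$, filter $\fu$ by root spaces. There is no contribution to $H^1$, and the only contribution to $H^2$ is $H^2(\fn)_{\alpha_2+3\alpha_3}\otimes e_{\alpha_1+\alpha_2+\alpha_3}$. Let $\fn'\subset\fn$ be generated by $e_{-\alpha_2}$ and $e_{-\alpha_3}$, and let $V\subset\fu$ be the five-dimensional simple module for the subalgebra of type $\mathsf B_2$ that contains~$e_{\alpha_1}$. Comparing the filtrations, we see that restriction embeds $H^2(\fn,\fu)_\gamma$ into $H^2(\fn',V)_\gamma$. The latter space vanishes by Kostant's theorem, as $\alpha_1+\alpha_2+\alpha_3$ is not an extreme weight of~$V$.

\textit{Case}~2: $\gamma$ involves $\alpha\in\Sigma^a$ and $\sigma,\sigma'\notin\Sigma^a$. Let $\alpha,\beta,\beta'$ be its nodes. Assume that $c_\sigma\ge c_{\sigma'}$ and $c_\sigma+c_{\sigma'}\ge3$. Then $c_\sigma\ge2$, and by Lemma~\ref{lem_table} the component of $\alpha$ is not of type~$\mathsf G_2$.

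If $\sigma$ has two nodes, these are $\beta,\beta'$, and both are positive. From $(\sigma,\sigma')\le0$ we get $\alpha\in\Supp\sigma'$. So $c_{\sigma'}=0$ and $c_\sigma=3$. Then $\sigma=\alpha_1+\alpha_3$ and $\sigma'=\alpha_2+\alpha_3$ in type $\mathsf C_3$, and $(\sigma,\sigma')>0$, a contradiction.

So $\sigma$ has one node, say~$\beta$, and $\beta'$ is a node of~$\sigma'$. If $c_\sigma=3$, then $\beta'$ lies in another component and is the only node of~$\sigma'$. Its coefficient is at least~$2$, contrary to Lemma~\ref{lem_Kostant}(c). Thus $c_\sigma=2$, $c_{\sigma'}\ge1$, and $\alpha\notin\Supp\sigma'$.

If $\sigma'$ has one node, Lemma~\ref{lem_table}(a) puts a double bond or a branch point on each of two sides of~$\alpha$, which is impossible. Otherwise $\beta$ is the non-positive node of~$\sigma'$. Then $\beta$ is short and the double bond lies in $\Supp\sigma'$. But in Lemma~\ref{lem_table}(a) with $c=2$, the root $\beta$ is short only when the double bond joins it to~$\alpha$. This is a contradiction.

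\textit{Case}~3: $\gamma=n\alpha+m\sigma$ with $c_\sigma\ge3$. By Lemma~\ref{lem_table}, $c_\sigma=3$, and the hypothesis gives $2n\le3m$. Assume that $n\ge2$, so that $m\ge2$. In type $\mathsf C_3$ this contradicts Lemma~\ref{lem_Kostant}(c). In type $\mathsf F_4$ the coefficient of $\gamma$ at $\alpha_3$ is at least~$6$. The bound in Lemma~\ref{lem_Kostant}(b) is a sum of three roots, one of them simple, supported on at most three simple roots including $\alpha_3$ and~$\alpha_4$. Its coefficient at $\alpha_3$ is at most~$5$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_model}
Let $\gamma$ satisfy the conclusion of Lemma~\textup{\ref{lem_H2}}. Let $\varphi$ be a cochain supported on $\ZZ^+\Sigma$ that is given by the datum in non-mixed degrees and has $\Omega_\delta=0$ for all $\delta\prec\gamma$. Then $o_\gamma=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_H1}(a), $H^1_\delta=0$ for all mixed $\delta\prec\gamma$. So any two cochains as in the statement are gauge equivalent in degrees $\prec\gamma$. It therefore suffices to find one of them, over $\oE$ and with any representative of the $\alpha$-structure, for which $o_\gamma=0$.

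\textit{Case}~1: $\gamma=\alpha+m\sigma$ with $c_\sigma=3$. Choose the representative with $\partial t_\sigma=0$. We look for components of degree $\alpha+j\sigma$ in $C^1(\fn)\otimes t_\sigma^j\partial$. The derivations occurring in $\Phi(t_\sigma)$ are Euler derivations multiplied by powers of~$t_\sigma$. So, by induction and \eqref{eqn_MC}, the curvature in degree $\alpha+j\sigma$ lies in $C^2(\fn)\otimes t_\sigma^j\partial$. For $j\ge1$ the support of $\alpha+j\sigma$ has at least three elements, hence $H^2(\fn)_{\alpha+j\sigma}=0$. The equation can thus be solved for every~$j$.

\textit{Case}~2: $\sum c_\sigma\le2$. Let $\Sigma'$ be the set of roots other than $\alpha$ involved in~$\gamma$. For the conic type, the $t_\sigma$ with $\sigma\in\Sigma'$ are binary forms of degrees~$c_\sigma$. They have at most two zeros altogether, so we can choose $x_1,x_2$ to make them monomials. For the toric type, put $\varrho=\varrho_1$. In both cases the $\alpha$-structure is $(x\varrho,0)$, the derivation $\varrho$ commutes with all Euler derivations, and
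\[
\varrho x=-x,\qquad\varrho t_\sigma=j_\sigma t_\sigma\quad\text{with integers }0\le j_\sigma\le c_\sigma.
\]

Put $\widetilde\Lambda=\Lambda\oplus\ZZ$, and write $\widetilde\varrho$ for the second coordinate. As $\Sigma$ is linearly independent, we can embed $\widetilde\Lambda$ into the weight lattice of $\widetilde G=G\times\Bbbk^\times$, compatibly with the projections to the weights of~$G$, so that $(\alpha,1)$ and $(\sigma,-j_\sigma)$ become $\alpha$ and~$\sigma$. Theorem~\ref{thm_ACF}(b) applies to $\widetilde G$, $\widetilde\Lambda$, $\widetilde\varrho$, and~$\Sigma'$. It gives a solution $\widetilde\varphi$ over $\Bbbk[\widetilde\Lambda]$ supported on $\ZZ^+(\Sigma'\cup\{\alpha\})$.

The valuation $\widetilde\varrho$ is non-special, defines a facet of the weight cone, and is positive on~$\alpha$. Since the datum of a $\widetilde G$-structure is admissible, the truncation of $\widetilde\varphi$ to the ray of $\alpha$ is an $\alpha$-structure having $\widetilde\varrho$ as a color. By Proposition~\ref{prop_b}, the truncation to $\ZZ^+\Sigma'$ agrees with $\Phi((\chi^{-\sigma})_{\sigma\in\Sigma'})$ up to a gauge transformation and the action of~$T_{\mathrm{ad}}$. We may therefore assume that these two truncations are exactly $(\chi^{-\alpha}\widetilde\varrho,0)$ and $\Phi((\chi^{-\sigma})_{\sigma\in\Sigma'})$.

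Now substitute $x$, $t_\sigma$, $\varrho$ for $\chi^{-\alpha}$, $\chi^{-\sigma}$, $\widetilde\varrho$. This turns $\widetilde\varphi$ into a solution over $\oE$ with the required non-mixed components.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_main}}

\begin{proof}[Existence]
Put $\Xi=\ZZ^+\Sigma$. In non-mixed degrees, define $\varphi$ by $\Phi(t)$ and by representatives of the $\alpha$-structures. The curvature vanishes in these degrees. By admissibility and Lemma~\ref{lem_regular}, for each $v\in\mathcal V$ there is a gauge transformation $g_v$ over a chart, supported on~$\Xi$, that makes these components regular.

We treat the mixed $\gamma\in\Xi$ in order of increasing height. At each step we choose $\varphi_\gamma$ over $E$ and modify every $g_v$ in degree~$\gamma$, so that $\Omega_\gamma=0$ and every $(g_v\varphi)_\gamma$ is regular. If $\gamma$ is the sum of two adjacent roots of~$\Sigma^a$, this is done by Proposition~\ref{prop_adjacent}. For other $\gamma$ we proceed as follows.

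\textit{Step}~1: $o_\gamma=0$. By induction and gauge invariance, $o_\gamma$ is represented at each $v\in\mathcal V$ by a regular cocycle. So its image in $H^2(\fn,\fu)_\gamma\otimes E_{-\gamma}$ is regular at all colors. If this image were nonzero, Lemma~\ref{lem_negative}(a) would show that $\gamma$ satisfies the hypotheses of Lemma~\ref{lem_H2}, and Proposition~\ref{prop_model} would give $o_\gamma=0$. Hence the image is zero.

By \eqref{eqn_sequence}, it remains to consider the situation of Lemma~\ref{lem_H1}(b). There $o_\gamma$ is represented by $\omega\otimes s$, where the derivation $s$ is defined modulo $EI_\gamma$. If $\alpha\perp\beta$, we can take $s=[\partial_\alpha,\partial_\beta]$ and apply Proposition~\ref{prop_orthogonal}. Otherwise the bivector $\gamma^\sharp\wedge s$ is well defined and regular at all $\alpha$-colors. Its weight $-\gamma$ pairs with $\alpha^\vee$ to $\langle\alpha^\vee,\beta\rangle-2\le-3$. So it vanishes by Lemma~\ref{lem_negative}(b), and $o_\gamma=0$.

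\textit{Step}~2: for each $v\in\mathcal V$, the equation for $g_v\varphi$ in degree $\gamma$ has a regular solution. We have to write a regular coboundary as the differential of a regular cochain. The outer complexes in \eqref{eqn_sequence} have constant differentials. So the only case to consider is again that of Lemma~\ref{lem_H1}(b), where we must show that a regular $s\in E'_{-\gamma}I_\gamma$ lies in $\cO I_\gamma$.

If it does not, then by Lemma~\ref{lem_Euler} the valuation $v$ is central, $v\in I_\gamma$, and $v(\gamma)=1$. Suppose that $\alpha\perp\beta$. By (AD2) the integers $v(\alpha)$ and $v(\beta)$ are at most~$1$, so one of them is zero. Then $v$ is special, which is not the case. Suppose that $\alpha$ and $\beta$ are adjacent. Then $(\gamma,\alpha)>0$ and $(\gamma,s_\alpha\beta)=(\beta,\beta)-(\alpha,\beta)>0$. So $v(\gamma)=v(\alpha)+v(s_\alpha\beta)$ is a sum of two positive integers, a contradiction.

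\textit{Step}~3. By Step~1, choose $\varphi_\gamma$ over $E$ with $\Omega_\gamma=0$. Then $(g_v\varphi)_\gamma$ differs from the regular cochain of Step~2 by a cocycle. This cocycle is a coboundary by Lemma~\ref{lem_H1}(a), and we remove it by modifying~$g_v$.

The complex $C^\bullet$ has only finitely many nonzero degrees, so the process ends with a solution~$\varphi$. It is regularizable at all $v\in\mathcal V$. It is integrable, because integrability concerns only non-mixed degrees. By Proposition~\ref{prop_MC} it defines a $G$-structure $A$ with $\Xi_A\subset\Xi$. The truncations of $\varphi$ to the rays of $\Sigma$ are not gauge equivalent to zero. Hence, by Lemma~\ref{lem_gauge}(a), $\QQ^+\Xi_A=\QQ^+\Sigma$ and the datum of $A$ is the given one.
\end{proof}

\begin{proof}[Uniqueness]
Let two $G$-structures have the given datum, and let $\varphi,\varphi'$ be corresponding solutions supported on $\QQ^+\Sigma$. By Proposition~\ref{prop_b}(a), their truncations to the face spanned by $\Sigma\setminus\Sigma^a$ are both gauge equivalent to~$\Phi(t)$. So, by Lemma~\ref{lem_gauge}(a), we may assume that $\varphi$ and $\varphi'$ agree in all non-mixed degrees.

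Let $\gamma$ be a degree of least height in which they differ. Then $\varphi_\gamma-\varphi'_\gamma$ is a cocycle. By Lemma~\ref{lem_H1}(a) it is a coboundary, except possibly when $\gamma=\alpha+\beta$ with $\alpha\in\Sigma^a$ and $\langle\alpha^\vee,\beta\rangle=-1$. In that case both functions $c$ are good at all $\alpha$-colors by Proposition~\ref{prop_necessary}. They coincide by~\eqref{eqn_unique}, so the difference is again a coboundary. We remove it by a gauge transformation of degree $\gamma$ and continue. Thus $\varphi$ and $\varphi'$ are gauge equivalent, and the two $G$-structures coincide.
\end{proof}

\section{Applications}\label{sec_appl}

\subsection{Isomorphism classes and the moduli scheme $\mathrm M_Y$}

Theorem~\ref{thm_main} and \cite[Theorem~1.12]{AB} give the following.

\begin{corollary}
Let $Y$ be a normal irreducible affine $T$-variety with dominant weights.
\begin{enumerate}
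\item The $G$-isomorphism classes of affine $G$-varieties $X$ with $X/\!/U\simeq Y$ are in bijection with the orbits of $\Aut^T(Y)$ on the set of admissible data.
\item If the weight spaces of $\Bbbk[Y]$ have finite dimension, the closed points of $\mathrm M_Y$ are in bijection with the admissible data.
\end{enumerate}
\end{corollary}

Applied to $G\times\Bbbk^\times$ and to section rings, part (a) also classifies normal projective $G$-varieties equipped with an ample $G$-linearized line bundle.

\subsection{Varieties with several $\mathbb P^1$-fibrations}

Let $S$ be a smooth irreducible projective variety, and let $\pi_i\colon S\to S_i$ ($1\le i\le n$) be surjective morphisms with general fibers $C_i\simeq\mathbb P^1$. The kernel $\mathcal T_i$ of $d\pi_i$ is a line bundle. Let $\Lambda\subset\Pic S$ be a lattice containing all $\mathcal T_i$ and an ample class, and suppose that $R=\bigoplus_{\lambda\in\Lambda}H^0(S,\lambda)$ is finitely generated.

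\begin{theorem}\label{thm_fibrations}
Suppose that the numbers $\mathcal T_j\cdot C_i$ form a Cartan matrix of finite type. Let $G$ be the connected reductive group with weight lattice~$\Lambda$, simple roots $\mathcal T_i$, and simple coroots~$C_i$. Then there is a normal affine $G$-variety $X$ with $\Bbbk[X]^U=R$ whose structures at the simple roots are of conic type and are given by the fibrations~$\pi_i$.
\end{theorem}

\begin{proof}
The weights of $R$ are dominant because the curves $C_i$ move. The $T$-stable prime divisors of $\Spec R$ correspond to the prime divisors of~$S$.

Put $\alpha=\mathcal T_i$, so that $E_{-\alpha}$ is the space of rational relative $1$-forms for~$\pi_i$. Restriction to the geometric generic fiber realizes $R$ by binary forms. We normalize the coordinates by $x_2^2\,d(x_1/x_2)=1$. The gauge class of $(x\varrho,0)$ does not depend on the remaining choice, and so defines an $\alpha$-structure of conic type. Its colors are the prime divisors of $S$ that dominate~$S_i$. The differences of its Riccati solutions are the forms $dz/z$, where $z$ is a ratio of linear forms.

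Let $D\subset S$ be a prime divisor that does not dominate~$S_i$. A local generator $\vartheta$ of $\mathcal T_i$ kills a function with nonzero order along~$D$. By \eqref{eqn_leading} it is logarithmic along $D$, so every $\vartheta z/z$ has non-negative value. Thus $D$ is $\alpha$-invariant.

Consequently, the datum with $\Sigma^a=\Pi$, these $\alpha$-structures, and $t=0$ is admissible. It remains to apply Theorem~\ref{thm_main}.
\end{proof}

Occhetta, Sol\'a Conde, Watanabe, and Wi\'sniewski~\cite{OSWW} proved that a Fano manifold whose elementary contractions are smooth $\mathbb P^1$-fibrations is a flag variety. In Theorem~\ref{thm_fibrations} the fibrations may degenerate arbitrarily, and the conclusion is that $S$ is birational to the quotient of a $G$-variety by~$B$.

\begin{example}
Let $S$ be a del Pezzo surface obtained by blowing up $n$ points of~$\mathbb P^2$, and let $\pi_i$ be the projection from the $i$th point. Then $C_i\cdot C_j=1$ for $i\ne j$ and $\mathcal T_i=-K_S-2C_i$. So the matrix $(\mathcal T_j\cdot C_i)$ is twice the identity. Hence the Cox ring of $S$ is the algebra of $U$-invariants of an affine variety of complexity~$2$ for a group of type~$\mathsf A_1^n$.
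\end{example}

\begin{remark}
Theorem~\ref{thm_main} describes the points of $\mathrm M_Y$ and not its scheme structure, which can be non-reduced already for toric~$Y$; see~\cite{ACF}. It would be interesting to extract the equations of $\mathrm M_Y$ from~\eqref{eqn_MC}, and to treat non-normal~$Y$.
\end{remark}

\end{document}
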